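\documentclass[10pt]{amsart}
\usepackage{amssymb,slashed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\go}{\mathring g}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Semiclassical limit to the Einstein--Vlasov equation]{On the Semiclassical Limit from the Einstein--Klein--Gordon and Einstein--Dirac Equations to the Einstein--Vlasov Equation}
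\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Einstein--Vlasov equation as the limit $\hbar\to0$ of the Einstein--Klein--Gordon and Einstein--Dirac equations for mixed states. The limiting spacetime is subject to no condition of symmetry, of smallness or of short existence time, and the metrics converge in $H^1$ at the rate $\hbar^2$. The proof carries over to a quasilinear setting the Hilbert--Schmidt estimate for square roots of density operators that Chong, Lafleche and Saffirio introduced for the Hartree equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

This article concerns the semiclassical limit of quantum matter coupled to its own gravitational field in general relativity. Let $\Sigma$ be a closed connected three-manifold and $M=[0,t_*]\times\Sigma$. We consider metrics $g$ on $M$, with signature $(-,+,+,+)$ and spacelike slices $\{t\}\times\Sigma$, solving
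\begin{equation}\label{eq:E}
\Ric(g)-\tfrac12R(g)\,g+\Lambda g=T,
\end{equation}
where $\Lambda\in\R$. Write $D_\mu=-i\hbar\,\partial_\mu$. In the \emph{Einstein--Klein--Gordon equation} with mass $m\ge0$, the matter is a family $\phi=(\phi_1,\dots,\phi_N)$ of complex functions, and
\begin{equation}\label{eq:KG}
\hbar^2\Box_g\phi=m^2\phi,\qquad T_{\mu\nu}=\re\langle D_\mu\phi,D_\nu\phi\rangle-\tfrac12g_{\mu\nu}\big(\langle D^\alpha\phi,D_\alpha\phi\rangle+m^2|\phi|^2\big).
\end{equation}
In the \emph{Einstein--Dirac equation}, the $\phi_j$ are spinors, and
\begin{equation}\label{eq:D}
(\slashed D+m)\phi_j=0,\qquad T_{ab}=\hbar\im\sum_j\phi_j^\dagger\gamma^0\gamma_{(a}\nabla_{b)}\phi_j .
\end{equation}
For this model we always assume that $m>0$ and that $\Sigma$ is orientable, hence parallelizable. Spinors are then $\C^4$-valued functions, relative to the frame $(e_a)$ formed by the unit normal $n=e_0$ and the orthonormalization of a fixed frame of $\Sigma$. The matrix $\gamma^0$ is Hermitian, the other $\gamma^a$ are anti-Hermitian, and
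\[
\gamma^a\gamma^b+\gamma^b\gamma^a=-2g^{ab},\qquad \nabla=\partial+\tfrac14g(\nabla e_a,e_b)\gamma^a\gamma^b,\qquad \slashed X=\gamma^aX_a,\qquad \slashed D=-i\hbar\slashed\nabla .
\]
In both models, $\phi$ represents the mixed state with density operator $(2\pi\hbar)^{-3}\sum_j|\phi_j\rangle\langle\phi_j|$. A state that fills a phase space region of fixed volume needs $N$ to be of order at least $\hbar^{-3}$.

The classical counterpart is the \emph{Einstein--Vlasov equation}. Its matter is a function $f\ge0$ on the mass shell $\mathcal P=\{p\in T^*M: p^\mu p_\mu=-m^2,\ p^0>0\}$, constant along the geodesic flow, and the source in \eqref{eq:E} is
\begin{equation}\label{eq:V}
T^f_{\mu\nu}=\int p_\mu p_\nu\,f\,\frac{dp_1\,dp_2\,dp_3}{J},\qquad J=|\det g|^{1/2}p^0 .
\end{equation}
Its Cauchy theory can be found in \cite{CB,Rin,And}.

For Newtonian gravity, the corresponding limit leads from the Hartree equation to the Vlasov--Poisson equation. It was obtained by compactness in \cite{LP,MM}, and with rates in strong norms in \cite{LS,CLS}. When the field itself solves a wave equation, the Vlasov--Maxwell equation was derived for extended charges in \cite{LeS}, and monokinetic limits were studied in \cite{Sal,BP}.

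In general relativity, formal derivations of the Vlasov equation from quantum fields go back to \cite{Win,CHH}, and the correspondence underlies the use of scalar fields as a model of collisionless matter \cite{WK}. Self-gravitating solutions with several fields are studied for instance in \cite{FSY,Alc}. The closest rigorous results concern Burnett's conjecture \cite{Bur} on high-frequency limits of \emph{vacuum} spacetimes; see the survey \cite{HL24}. There, null dusts were realized as limits for angularly regular spacetimes \cite{LR} and for small data \cite{Tou}, and massless Vlasov matter for small data with a $U(1)$ symmetry \cite{HL25}. To our knowledge, the Einstein--Vlasov equation had not been rigorously obtained from \eqref{eq:KG} or \eqref{eq:D}, even for small data.

Our aim is to prove this limit for large data without symmetry. The obstacle is that a perturbation $h$ of the metric changes the phase of each $\phi_j$ by an amount of order $h/\hbar$, so that the usual energy estimates are not uniform in $\hbar$. We overcome it with the idea of \cite{CLS}. One works in Hilbert--Schmidt norm with a square root of the density operator, for which the perturbation enters only through a commutator. A quadratic norm is also what the energy estimate for \eqref{eq:E} requires.

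\subsection{Notations}

From now on $(\go,f)$ is a smooth solution of the Einstein--Vlasov equation on $M$. After transporting the coordinates along the normals to the slices, $\go=-\nu^2dt^2+\go_t$. Implicit constants may depend on this solution and on the Sobolev index, but never on $\hbar\in(0,1]$.

\subsubsection{Functional spaces}
Let $\nabla_x$ be the covariant derivative of a fixed metric on $\Sigma$, and $\partial=(\partial_t,\nabla_x)$. Fix an integer $s\ge2$. For tensors and for Hilbert space valued functions, set
\[
\nrm u_s=\sum_{j\le s}\nrm{(\hbar\nabla_x)^ju}_{L^2(\Sigma)} .
\]
We write $O_s(\delta)$ for a quantity with $\nrm\cdot_s\lesssim\delta$. The usual Sobolev and Moser inequalities, in the variable $x/\hbar$, give
\begin{equation}\label{eq:prod}
\nrm u_{L^\infty}\lesssim\hbar^{-3/2}\nrm u_s,\qquad
\nrm{(\hbar\nabla_x)^ju\,(\hbar\nabla_x)^kv}_{L^2}\lesssim\hbar^{-3/2}\nrm u_s\nrm v_s\quad(j+k\le s).
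\end{equation}
They also give, for smooth $G$ and $\nrm u_s\lesssim\hbar^{3/2}$,
\begin{equation}\label{eq:moser}
\nrm{G(\cdot,u)-G(\cdot,0)}_s\lesssim\nrm u_s,\qquad \nrm{G(\cdot,u)\,v}_s\lesssim\nrm v_s .
\end{equation}
Finally,
\begin{equation}\label{eq:agmon}
\nrm u_{L^\infty}\lesssim\hbar^{-1/2}\big(\nrm u_s+\nrm{\nabla_xu}_s\big),\qquad
\nrm{uv}_s\lesssim\hbar^{-1/2}\big(\nrm u_s+\nrm{\nabla_xu}_s\big)\nrm v_s .
\end{equation}
The first bound is Agmon's inequality $\nrm u^2_{L^\infty}\lesssim\nrm u_{H^1}\nrm u_{H^2}$. The second follows from it, from Leibniz's rule, and from \eqref{eq:prod} applied to $\hbar\nabla_xu$.

\subsubsection{Quantization and square roots}
On $\TT^3=(\R/2\pi\mathbb Z)^3$, define $\Op(a)e^{ik\cdot x}=a(x,\hbar k)e^{ik\cdot x}$. Let $\cS$ be the class of scalar or matrix symbols $a(t,x,p)$ that are smooth and of Schwartz class in $p$, uniformly in $\hbar$. With $\eta=-i\hbar$, the symbols of $\Op(a)\Op(b)$ and of $\Op(a)^*$ belong to $\cS$ and have the asymptotic expansions \cite[Chapters~4 and~5]{Zw}
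\begin{equation}\label{eq:calc}
\sum_\alpha\frac{\eta^{|\alpha|}}{\alpha!}\,\partial_p^\alpha a\,\partial_x^\alpha b
\qquad\text{and}\qquad
\sum_\alpha\frac{\eta^{|\alpha|}}{\alpha!}\,\partial_p^\alpha\partial_x^\alpha a^\dagger .
\end{equation}
We write $\re A=(A+A^*)/2$.

We identify an operator $A$ with the field whose components are $\phi_k=\hbar^{3/2}A(e^{ik\cdot x})$, $k\in\mathbb Z^3$. For a $4\times4$ matrix symbol, each column is a spinor. The density operator of this field is $AA^*$, so the field is a square root of it, and
\[
\nrm A_{L^2}=(2\pi\hbar)^{3/2}\nrm A_{\mathrm{HS}} .
\]
Right multiplication by a scalar operator $B$ acts on the index $k$ as an operator that does not depend on $x$ and has the same norm as $B$. In particular, right multiplication by a unitary preserves $\nrm\cdot_s$ and all pointwise inner products. By Poisson's summation formula, for $a,b\in\cS$,
\begin{equation}\label{eq:poisson}
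\langle\Op(a),\Op(b)\rangle(x)=\hbar^3\sum_k\tr(a^\dagger b)(x,\hbar k)=\int\tr(a^\dagger b)\,dp+O(\hbar^\infty),
\end{equation}
together with all derivatives.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $(\go,f)$ be a smooth solution of the Einstein--Vlasov equation on $M$ with $\sqrt f\in C_c^\infty(\mathcal P)$ and $f\not\equiv0$. Consider either of the models \eqref{eq:KG} and \eqref{eq:D}. For all small $\hbar$, it has a smooth solution $(g,\phi)$, coupled to \eqref{eq:E} and defined on all of $M$, with $N\le C\hbar^{-3}$ and
\begin{equation}\label{eq:main}
\sup_{t\in[0,t_*]}\Big(\nrm{g-\go}_{H^1}+\nrm{\partial_t(g-\go)}_{L^2}+\nrm{T-T^f}_{L^2}\Big)\le C\hbar^2,
\qquad \nrm{g-\go}_{C^1(M)}\le C\hbar^{1/2}.
\end{equation}
Moreover, for $b\in C_c^\infty(T^*\Sigma)$ and any semiclassical quantization $\Op_\Sigma$, uniformly in $t$,
\begin{equation}\label{eq:wigner}
\int_\Sigma\langle\phi,\Op_\Sigma(b)\phi\rangle\,d\mathrm{vol}_{\go_t}=\int_{T^*\Sigma}b\,f\,E^{-\kappa}\,dx\,dp+O(\hbar).
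\end{equation}
Here $E=\nu p^0$ is the energy, $\kappa=1$ for \eqref{eq:KG}, and $\kappa=0$ for \eqref{eq:D}.
\end{theorem}

The compactness of $\Sigma$ can be removed, which covers asymptotically flat spacetimes.

\begin{cor}\label{cor:open}
Let $(\go,f)$ be a smooth, connected, globally hyperbolic solution of the Einstein--Vlasov equation, orientable in the case of \eqref{eq:D}. Assume that $\sqrt f$ is smooth, is not identically zero, and has compact support above each compact set. Then each compact subset of the spacetime has a neighbourhood on which, for small $\hbar$, there are solutions with $N\le C\hbar^{-3}$ that satisfy \eqref{eq:main}.
\end{cor}

\begin{remark}
The function $f$ may vanish on open sets of spacetime, and nothing is assumed about conjugate points or trapped surfaces. On the other hand, we use mixed states in an essential way. We prove nothing about a bounded number of fields, nor about Burnett's conjecture in vacuum.
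\end{remark}

\subsubsection{Strategy and auxiliary field}
As in \cite{CLS}, we compare the quantum solution with an auxiliary linear evolution in the classical field. We build it near individual geodesics.

Each geodesic issued from $\supp f$ has a neighbourhood with coordinates $(t,x)\in[0,t_*]\times B$, where $t$ is the time of $M$ and $B$ is a ball in $\TT^3$. Take a partition of unity $\sum_l\theta_l^2=1$ on the initial support of $f$, and extend it as a constant along the geodesic flow. If it is fine enough, $f$ is a finite sum of solutions $f_l=\theta_l^2f$ of the Vlasov equation, and each $\sqrt{f_l}$ is smooth and compactly supported in one such chart.

In this chart, parametrize $\mathcal P$ by $p_0=-\omega(t,x,p_1,p_2,p_3)$, and raise indices with $\go$. Choose a real cutoff $\chi\in C_c^\infty$ equal to $1$ near $\supp f_l$, and vanishing near $p=0$ if $m=0$. Define unitary operators by
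\[
i\hbar\,\partial_t\tilde U=\Omega\tilde U,\qquad\tilde U(0)=1,\qquad\Omega=\re\Op(\chi\omega).
\]
The field $\Op(a)\tilde U$ vanishes wherever $a(t,x,\cdot)$ does. It therefore extends by zero to $M$ if $a$ is supported in $\supp f_l$. We let $\cH$ be the orthogonal sum over $l$ of the $\ell^2$ spaces of indices.

\begin{prop}\label{prop:aux}
For each $l$ there is a symbol $a=a_0+\eta a_1+\eta^2a_2$, whose coefficients are smooth, independent of $\hbar$ and supported in $\supp f_l$, such that $\tilde\phi=\bigoplus_l\Op(a)\tilde U$ has the following properties on the metric $\go$.
\begin{enumerate}
\item In each chart, $(m^2-\hbar^2\Box)\tilde\phi$, respectively $(\slashed D+m)\tilde\phi$, lies in $\hbar^3\Op(\cS)\tilde U$.
\item One has $|a_0|^2=f_l/J$, respectively $(\slashed p+m)a_0=0$ and $\tr(a_0^\dagger\gamma^0\gamma^ba_0)=p^bf_l/J$.
\item The stress-energy tensor of $\tilde\phi$ is $T^f+O(\hbar^2)$ in $C^k(M)$, for every $k$.
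\end{enumerate}
\end{prop}

This is proved in Section~\ref{sec:aux}. In \cite{CLS}, the positive square root solves a commutator equation, for which \eqref{eq:KG} and \eqref{eq:D} offer no direct substitute. However, a square root is only determined up to a unitary factor on the right. We let this factor depend on the unknown metric, in such a way that the commutator reappears.

\subsubsection{A more precise version of the main theorem}
An initial data set consists of a metric $\bar g$ and a symmetric tensor $K$ on $\Sigma$, of $\phi$, and of $D_n\phi$ in the case of \eqref{eq:KG}. It must satisfy the constraints
\begin{equation}\label{eq:constr}
R(\bar g)+(\tr K)^2-|K|^2-2\Lambda=2T(n,n),\qquad \dv K-d\tr K=T(n,\cdot).
\end{equation}
In the case of \eqref{eq:D}, the normal derivative of $\phi$ is defined by the equation. We work in the wave map gauge \cite{CB}, in which
\[
F^\lambda:=g^{\mu\nu}\big(\Gamma^\lambda_{\mu\nu}-\mathring\Gamma^\lambda_{\mu\nu}\big)=0 .
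\]
At $t=0$ we thus set $g=-\nu^2dt^2+\bar g$ and $\partial_tg_{ij}=2\nu K_{ij}$, and we determine $\partial_tg_{0\mu}$ by $F=0$. Write
\[
h=g-\go,\qquad\Phi=(D_0\phi,\dots,D_3\phi,m\phi),
\]
and define $\tilde\Phi$ in the same way from $\tilde\phi$.

\begin{theorem}\label{thm:main2}
There are $c,C,\hbar_0>0$ with the following property. Let $\hbar\le\hbar_0$, and take a smooth initial data set whose matter fields have finitely many nonzero components in $\cH$. Assume that
\[
\cE_0:=\Big(\nrm h_s+\nrm{\partial h}_s+\nrm{\Phi-\tilde\Phi}_s+\hbar\nrm{\phi-\tilde\phi}_s\Big)\Big|_{t=0}\le c\,\hbar^{3/2}.
\]
Then the solution exists on $M$, and there are unitary operators $\cU(t)$ on $\cH$ such that
\[
\sup_{t\in[0,t_*]}\Big(\nrm h_s+\nrm{\partial h}_s+\nrm{T-T^f}_s+(m+\hbar)\nrm{\phi-\cU\tilde\phi}_s\Big)\le C(\cE_0+\hbar^2).
\]
\end{theorem}

Data with $\cE_0\lesssim\hbar^2$ are constructed in Proposition~\ref{prop:data}.

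\section{Stability estimates for the Einstein--Klein--Gordon and Einstein--Dirac equations}

\subsection{Reduced equations}

We first put both models in a common form. The reduction is classical \cite{CB,Rin}, and so is the use of the squared Dirac operator \cite{BCIY}. Set
\[
\mathring\Box_g=g^{\mu\nu}\mathring\nabla_\mu\mathring\nabla_\nu,\qquad P_g=m^2-\hbar^2\mathring\Box_g,
\]
where $P_g$ acts on each component of $\phi$ as on a scalar. There is a smooth function $\mathcal Q$, depending also on $(t,x)$, such that
\[
\Ric_{\alpha\beta}=-\tfrac12\mathring\Box_gh_{\alpha\beta}+\nabla_{(\alpha}F_{\beta)}+\mathcal Q_{\alpha\beta}(g,\mathring\nabla h).
\]
The reduced Einstein equation is
\begin{equation}\label{eq:R1}
\mathring\Box_gh=2\mathcal Q(g,\mathring\nabla h)-2\Lambda g-2T+(\tr_gT)\,g .
\end{equation}
Its right-hand side vanishes for $(g,T)=(\go,T^f)$.

We replace the Klein--Gordon equation by $P_g\phi=0$, and the Dirac equation by
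\begin{equation}\label{eq:sq}
(m-\slashed D)\big(m+\slashed D-\tfrac{i\hbar}4\slashed F\big)\phi=0 .
\end{equation}
We claim that second derivatives of $g$ enter \eqref{eq:sq} only through $\mathring\Box_gh$. Write $\equiv$ for equality up to smooth functions of $(g,\partial g)$ and terms linear in $\mathring\Box_gh$. The frame is a pointwise function of $g$. Hence, by the formula for the Christoffel symbols,
\[
\dv g(\nabla e_a,e_b)\equiv\tfrac12(\nabla_aF_b-\nabla_bF_a),\qquad R\equiv\dv F .
\]
By the Lichnerowicz formula $\slashed\nabla^2=-\nabla^a\nabla_a+R/4$, the coefficient of order zero of $\slashed\nabla^2$ is
\[
\equiv-\tfrac18\gamma^a\gamma^b(\nabla_aF_b-\nabla_bF_a)+\tfrac14\dv F=-\tfrac14\gamma^a\gamma^b\nabla_aF_b .
\]
It cancels in $\slashed\nabla(\slashed\nabla+\frac14\slashed F)$, which proves the claim.

After substituting \eqref{eq:R1} for $\mathring\Box_gh$, both matter equations take the form
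\begin{equation}\label{eq:R2}
P_g\phi=\hbar\,\mathcal B(g,\partial g,T)\,\Phi,\qquad T=\mathcal T(g,\hbar\partial g)[\Phi,\Phi].
\end{equation}
Here $\mathcal B$ and $\mathcal T$ are smooth in their arguments, in $(t,x)$ and in $\hbar\in[0,1]$, and $\mathcal B=0$ for \eqref{eq:KG}. The matrix $\mathcal B$ does not act on $\cH$, and the real quadratic form $\mathcal T$ is invariant under the unitary group of $\cH$. Proposition~\ref{prop:aux}(1) gives
\begin{equation}\label{eq:auxR2}
P_{\go}\tilde\phi=\hbar\,\mathcal B(\go,\partial\go,T^f)\,\tilde\Phi+O_s(\hbar^3).
\end{equation}

Equations \eqref{eq:R1} and \eqref{eq:R2} form a system of quasilinear wave equations. Components of $\phi$ with zero data remain zero, so the system is finite. It has a unique smooth local solution. This solution continues as long as $h$ is uniformly small and $(h,\phi)$ and its time derivative are bounded in $H^3\times H^2$.

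\begin{lem}\label{lem:gauge}
If the data satisfy \eqref{eq:constr}, the solution of \eqref{eq:R1}--\eqref{eq:R2} has $F=0$ and solves the original equations.
\end{lem}

\begin{proof}
In the Dirac case, $(m+\slashed D-\frac{i\hbar}4\slashed F)\phi$ vanishes at $t=0$ and is annihilated by $m-\slashed D$, so it vanishes everywhere. In the scalar case, $\Box_g=\mathring\Box_g-F^\lambda\partial_\lambda$. Thus in both cases the matter equation holds up to an error linear in $F$.

By Noether's identity, $\dv T$ is linear in this error and its first derivatives (see \cite{BG} for spinors). The contracted Bianchi identity then gives a linear homogeneous wave equation for $F$. At $t=0$ we have $F=0$, and \eqref{eq:constr} gives $\nabla F=0$. Hence $F=0$.
\end{proof}

\subsection{A semiclassical inequality for commutators}

The next lemma is a variant of the Hilbert--Schmidt commutator estimate of \cite[Section~2]{CLS}.

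\begin{lem}\label{lem:com}
Let $b,c\in\cS$, with $b$ scalar and real, and let $u$ be a real function on $\TT^3$. Then
\begin{gather}
\nrm{u\Op(c)}_s+\nrm{\Op(c)\,u}_s\lesssim\nrm u_s,\qquad\nrm{[u,\Op(c)]}_s\lesssim\hbar\nrm{\nabla_xu}_s,\label{eq:com1}\\
\nrm{\Op(c)\re(u\Op(b))-u\Op(cb)}_s\lesssim\hbar\big(\nrm u_s+\nrm{\nabla_xu}_s\big).\label{eq:com2}
\end{gather}
\end{lem}

\begin{proof}
By Poisson's formula, the kernel of $\Op(c)$ is bounded by $C\hbar^{-3}\langle|x-y|/\hbar\rangle^{-4}$. This gives the $L^2$ version of the first inequality and, by Schur's test, a uniform bound on the operator norm. It also gives
\[
\nrm{[u,\Op(c)]}_{L^2}^2\lesssim\hbar^{-3}\int\langle z/\hbar\rangle^{-8}\,\nrm{u-u(\cdot-z)}_{L^2}^2\,dz\lesssim\hbar^2\nrm{\nabla_xu}_{L^2}^2 .
\]
Differentiating a field means composing the operator with $D_j$ on the left. We have $D_j\Op(c)\in\Op(\cS)$, and
\[
D_j[u,\Op(c)]=-i\hbar(\partial_ju)\Op(c)+[u,D_j\Op(c)].
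\]
So \eqref{eq:com1} follows by induction on the number of derivatives. Finally,
\begin{align*}
\Op(c)\,u\Op(b)&=u\Op(c)\Op(b)-[u,\Op(c)]\Op(b),\\
\Op(c)\Op(b)^*u&=u\Op(c)\Op(b)^*-[u,\Op(c)\Op(b)^*].
\end{align*}
Both $\Op(c)\Op(b)$ and $\Op(c)\Op(b)^*$ lie in $\Op(cb)+\hbar\Op(\cS)$. Thus \eqref{eq:com2} follows from \eqref{eq:com1}.
\end{proof}

\subsection{The modulated square root}

In the rest of this section, $g$ is a smooth metric on $[0,t_1]\times\Sigma$, with $t_1\le t_*$, such that
\begin{equation}\label{eq:boot}
\cE_g(t):=\nrm h_s+\nrm{\partial h}_s\le\hbar^{3/2}.
\end{equation}
Put $q^{\mu\nu}=g^{\mu\nu}-\go^{\mu\nu}$. For small $\hbar$, \eqref{eq:prod}--\eqref{eq:agmon} give
\begin{equation}\label{eq:q}
\nrm{\partial g}_{L^\infty}\lesssim1,\qquad\nrm q_s+\nrm{\partial q}_s\lesssim\cE_g,\qquad\nrm q_{L^\infty}\lesssim\hbar,\qquad\nrm{qv}_s\lesssim\hbar\nrm v_s .
\end{equation}

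To first order, replacing $\go$ by $g$ changes the frequency $\omega$ by $q^{\mu\nu}p_\mu p_\nu/(2p^0)$. We put this change into the right unitary factor. In each chart, choose $\zeta\in C_c^\infty(B)$ equal to $1$ near the spatial projection of $\supp f_l$, and set
\[
b_{\mu\nu}=\chi\,\frac{p_\mu p_\nu}{2p^0},\qquad\Theta=\re\big(\zeta q^{\mu\nu}\Op(b_{\mu\nu})\big),\qquad i\hbar\,\partial_tU=(\Omega+\Theta)U,\qquad U(0)=1 .
\]
The generator is bounded and self-adjoint, so $U$ is unitary. Define
\[
\phi^\sharp=\bigoplus_l\Op(a)U=\cU\tilde\phi,
\]
where $\cU(t)$ is the unitary of $\cH$ induced by right multiplication by $\tilde U^*U$ in each chart. Let $\Phi^\sharp=(D_\mu\phi^\sharp,m\phi^\sharp)$.

\begin{prop}\label{prop:mod}
Under \eqref{eq:boot},
\[
\Phi^\sharp=\cU\tilde\Phi+O_s(\cE_g),\qquad P_g\phi^\sharp=\cU P_{\go}\tilde\phi+O_s(\hbar\,\cE_g).
\]
\end{prop}

\begin{proof}
We work in one chart. Let $A=\Op(a)$, and define $A_\mu$ and $A_{\mu\nu}$ by
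\[
D_\mu(A\tilde U)=A_\mu\tilde U,\qquad D_\mu D_\nu(A\tilde U)=A_{\mu\nu}\tilde U .
\]
Thus $A_j=D_jA$ and $A_0=D_0A-A\Omega$. By \eqref{eq:calc},
\begin{equation}\label{eq:Amu}
A_\mu\in\Op(p_\mu a)+\hbar\Op(\cS),\qquad A_{\mu\nu}\in\Op(p_\mu p_\nu a)+\hbar\Op(\cS).
\end{equation}
Since $D_0U=-(\Omega+\Theta)U$, we find
\begin{align*}
D_\mu(AU)&=\big(A_\mu-\delta_\mu^0A\Theta\big)U,\\
D_\mu D_\nu(AU)&=\big(A_{\mu\nu}-\delta^0_\mu A_\nu\Theta-\delta^0_\nu A_\mu\Theta+\delta^0_\mu\delta^0_\nu Z\big)U,
\end{align*}
where
\[
Z=-A\,(D_0\Theta)+A[\Theta,\Omega]+A\Theta^2 .
\]
By \eqref{eq:com1}, $\Op(c)\Theta=O_s(\cE_g)$ for every $c\in\cS$. This proves the first assertion.

Next we show that $Z=O_s(\hbar\,\cE_g)$. Its first term is $\hbar$ times an expression linear in $q$ and $\partial_tq$, which is bounded by \eqref{eq:com1}. For the second term, \eqref{eq:com2} and \eqref{eq:calc} show that both $A\Theta\Omega$ and $A\Omega\Theta$ equal $q^{\mu\nu}\Op(\omega b_{\mu\nu}a)+O_s(\hbar\,\cE_g)$. For the third, the operator norm of $\Theta$ is at most $C\nrm q_{L^\infty}\lesssim\hbar$.

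Now $P_g=g^{\mu\nu}(D_\mu D_\nu+i\hbar\mathring\Gamma^\lambda_{\mu\nu}D_\lambda)+m^2$. Therefore
\begin{align*}
P_g(AU)\,U^*-P_{\go}(A\tilde U)\,\tilde U^*
={}&q^{\mu\nu}A_{\mu\nu}-2\go^{0\mu}A_\mu\Theta\\
&-2q^{0\mu}A_\mu\Theta+g^{00}Z+i\hbar\,q^{\mu\nu}\mathring\Gamma^\lambda_{\mu\nu}A_\lambda-i\hbar\,g^{\mu\nu}\mathring\Gamma^0_{\mu\nu}A\Theta .
\end{align*}
Each term on the second line is $O_s(\hbar\,\cE_g)$, by \eqref{eq:q}, \eqref{eq:moser} and the preceding bounds. On the first line, \eqref{eq:Amu} and \eqref{eq:com2} give
\[
2\go^{0\mu}A_\mu\Theta=2q^{\mu\nu}\Op(p^0b_{\mu\nu}a)+O_s(\hbar\,\cE_g)=q^{\mu\nu}A_{\mu\nu}+O_s(\hbar\,\cE_g).
\]
So these two terms cancel to the required order.
\end{proof}

\subsection{Energy estimate}

\begin{lem}\label{lem:energy}
Assume \eqref{eq:boot}, and let $0\le\mu\le m/\hbar$. Let $u$ be a tensor or a Hilbert space valued function with $\mathring\Box_gu-\mu^2u=G$. Then $\mathcal N=\nrm{\partial u}_s+(1+\mu)\nrm u_s$ satisfies
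\[
\mathcal N(t)\lesssim\mathcal N(0)+\int_0^t\nrm G_s\,dt' .
\]
\end{lem}

\begin{proof}
For small $\hbar$, the function $-g^{00}$ and the matrix $(g^{ij})$ are uniformly positive in the product coordinates of $M$. Without additional derivatives, the assertion is the usual energy estimate, whose constant depends only on these bounds and on $\nrm{\partial g}_{L^\infty}$.

Now localize in $x$, divide the equation by $g^{00}$, and apply $(\hbar\nabla_x)^j$ with $j\le s$. Apart from $\partial_t^2u$, which has a constant coefficient, each second derivative contains a spatial derivative. The commutators with the principal part and with the mass term are thus sums of terms
\[
(\hbar\nabla_x)^k\nabla_xc\cdot(\hbar\nabla_x)^{k'}\partial u
\qquad\text{and}\qquad
\hbar\mu\,(\hbar\nabla_x)^k\nabla_xc\cdot(\hbar\nabla_x)^{k'}\mu u,
\]
where $k+k'\le s$ and $c$ is a smooth function of $(t,x,g)$. By \eqref{eq:moser}, $\nabla_xc$ is a fixed smooth function plus $O_s(\hbar^{3/2})$. Since $\hbar\mu\le m$, \eqref{eq:prod} bounds these terms by $C\mathcal N$ in $L^2$. The lower order terms are bounded by $C\mathcal N$ using \eqref{eq:moser}. Gr\"onwall's lemma concludes the proof.
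\end{proof}

\begin{prop}\label{prop:stab}
Let $(g,\phi)$ be a smooth solution of \eqref{eq:R1}--\eqref{eq:R2} on $[0,t_1]$, and set
\[
\cE=\cE_g+\nrm{\Phi-\Phi^\sharp}_s+\hbar\nrm{\phi-\phi^\sharp}_s .
\]
If $\cE\le\hbar^{3/2}$ on $[0,t_1]$, then on this interval
\[
\cE+\nrm{T-T^f}_s\le C_1(\cE_0+\hbar^2),
\]
where $C_1$ does not depend on $t_1$ or $\hbar$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:mod}, $\Phi=\cU\tilde\Phi+O_s(\cE)$. By \eqref{eq:poisson}, the field $\cU\tilde\Phi$ and its derivatives $(\hbar\nabla_x)^j\cU\tilde\Phi$ are uniformly bounded. Expand the quadratic form $\mathcal T$ and use its unitary invariance. With \eqref{eq:prod}, \eqref{eq:moser} and Proposition~\ref{prop:aux}(3), this gives
\begin{equation}\label{eq:Tdiff}
\nrm{T-T^f}_s\lesssim\cE+\hbar^{-3/2}\cE^2+\hbar^2\lesssim\cE+\hbar^2 .
\end{equation}
The right-hand side of \eqref{eq:R1} vanishes at $(\go,T^f)$, so \eqref{eq:moser} yields
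\[
\mathring\Box_gh=O_s(\cE+\hbar^2).
\]
For $\psi=\phi-\phi^\sharp$, we obtain from \eqref{eq:R2}, \eqref{eq:auxR2} and Proposition~\ref{prop:mod}
\[
P_g\psi=\hbar\,\mathcal B(g,\partial g,T)\,\Phi-\hbar\,\mathcal B(\go,\partial\go,T^f)\,\cU\tilde\Phi+O_s(\hbar\,\cE+\hbar^3)=O_s(\hbar\,\cE+\hbar^3).
\]
In other words,
\[
(\mathring\Box_g-m^2\hbar^{-2})(\hbar\psi)=O_s(\cE+\hbar^2).
\]
Apply Lemma~\ref{lem:energy} to $h$ with $\mu=0$, and to $\hbar\psi$ with $\mu=m/\hbar$. The sum of the two quantities $\mathcal N$ is equivalent to $\cE$, so
\[
\cE(t)\lesssim\cE(0)+\int_0^t(\cE+\hbar^2)\,dt' .
\]
Since $\cU(0)=1$, Proposition~\ref{prop:mod} gives $\cE(0)\lesssim\cE_0$. The result follows from Gr\"onwall's lemma and \eqref{eq:Tdiff}.
\end{proof}

\section{Semiclassical limit in the energy norm}

The data of $(\go,\tilde\phi)$ satisfy the constraints only up to $O(\hbar^2)$. We first correct them. We then prove the main theorems, and finally construct $\tilde\phi$.

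\subsection{Solving the constraints}

We use Moncrief's description of the cokernel of the linearized constraints \cite{Mon}, and elliptic variations as in \cite{CS}. The matter is used to eliminate the cokernel.

\begin{prop}\label{prop:data}
For small $\hbar$ there is a smooth solution of \eqref{eq:constr} with $\cE_0\lesssim\hbar^2$, whose matter fields have at most $C\hbar^{-3}$ nonzero components.
\end{prop}

\begin{proof}
\emph{The constraint map.} For a real $\sigma\in C_c^\infty(T^*\Sigma)$, take as datum for $\phi$ the field with symbol $(1+\sigma)a$ in each chart. In the scalar case, take as datum for $D_n\phi$ the field with symbol $(1+\sigma)a^n$, where $a^n$ is the expansion of the symbol of $D_n\tilde\phi(0)$ up to order $\eta^2$. These symbols are supported in a fixed compact set, so at most $C\hbar^{-3}$ components are nonzero.

Let $\cC_\hbar(\bar g,K,\sigma)$ be the difference of the two sides of \eqref{eq:constr} for these data. Its matter terms are smooth pointwise functions of $(\bar g,\hbar\nabla_x\bar g,\hbar K)$, with coefficients of the form \eqref{eq:poisson}. Fix $r\ge s+2$, and restrict $\sigma$ to a finite dimensional space. Near the classical data $z_0=(\go_0,\mathring K,0)$ we then have
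\[
\cC_\hbar=\cC_0+O(\hbar)
\]
in the $C^2$ norm of maps from $(\bar g,K,\sigma)$, with $\bar g\in H^{r+2}$ and $K\in H^{r+1}$, to $H^r$. The matter terms of $\cC_0$ depend neither on $K$ nor on derivatives of $\bar g$. Proposition~\ref{prop:aux} gives $\cC_\hbar(z_0)=O(\hbar^2)$. It also shows that, at $\hbar=0$ and $\bar g=\go_0$, the matter terms are those of the distribution $(1+\sigma)^2f$.

\emph{Surjectivity of the linearization.} Let $L=d\cC_0(z_0)$. Consider first the variations
\[
\delta\bar g=w\,\go_0,\qquad\delta K=\mathcal L_Y\go_0-(\dv Y)\,\go_0,\qquad\sigma=0 .
\]
On these, $L$ has principal part $(-2\Delta w,\ \Delta Y+\nabla\dv Y)$, which is elliptic. Their image in $H^r$ is therefore closed, and its annihilator is a finite dimensional space of smooth pairs $(X^0,X)$, each consisting of a function and a vector field. Suppose that such a pair also annihilates the images of all smooth variations. We show that it is zero.

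The variations in $\sigma$ give
\[
\int_\Sigma\int\sigma\;p(n)\;p(2X^0n+X)\;f\,\frac{dp}{J}\,d\mathrm{vol}=0\qquad\text{for all }\sigma .
\]
Since $p(n)=-E<0$, it follows that $p(2X^0n+X)=0$ wherever $f>0$. An open piece of the mass shell spans the cotangent space. Hence $(X^0,X)$ vanishes on the nonempty open set where $f(0,x,\cdot)\not\equiv0$.

The variations in $K$ show that $\nabla_{(i}X_{j)}-(\dv X)\go_{ij}$ is $X^0$ times a smooth tensor. The variations in $\bar g$ show that $\nabla_i\nabla_jX^0-(\Delta X^0)\go_{ij}$ is linear in $(X^0,X,\nabla X)$. Taking traces, the same statements hold for $\nabla_{(i}X_{j)}$ and $\nabla_i\nabla_jX^0$. As for Killing fields, $\nabla^2X$ is a linear combination of $X$ and of the first derivatives of $\nabla_{(i}X_{j)}$. Thus $(X^0,\nabla X^0,X,\nabla X)$ solves a linear homogeneous differential equation along every curve. Since $\Sigma$ is connected, it vanishes identically.

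Consequently there is a finite dimensional space $V$ of smooth variations $(\delta\bar g,\delta K,\sigma)$ such that $L$ maps $\{(w,Y)\in H^{r+2}\}\oplus V$ onto $H^r$.

\emph{Conclusion.} Restrict $\cC_\hbar$ to $z_0$ plus these variations. For small $\hbar$, its differential at $z_0$ has a uniformly bounded right inverse, and its second derivatives are uniformly bounded. The contraction principle gives a zero of $\cC_\hbar$ at distance $O(\hbar^2)$ from $z_0$. The pair $(w,Y)$ solves a quasilinear elliptic system with smooth coefficients, so it is smooth.

At $t=0$, both $h$ and $\partial h$ are $O(\hbar^2)$ in $H^r$. Since $\sigma=O(\hbar^2)$, the fields $\phi-\tilde\phi$ and $\Phi-\tilde\Phi$ are $O_s(\hbar^2)$. For the time derivative of the spinors, this uses Proposition~\ref{prop:aux}(1).
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
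Choose $c$ and $\hbar_0$ so small that $C_1(c\hbar^{3/2}+\hbar^2)\le\frac12\hbar^{3/2}$ for $\hbar\le\hbar_0$, and that $\cE(0)\le\frac12\hbar^{3/2}$. By Proposition~\ref{prop:stab} and continuity, $\cE\le\frac12\hbar^{3/2}$ as long as the solution of \eqref{eq:R1}--\eqref{eq:R2} exists. For fixed $\hbar$, this bounds $(h,\phi)$ and its time derivative in $H^3\times H^2$, and it keeps $h$ uniformly small. The solution therefore exists on $M$. It satisfies the estimate by Proposition~\ref{prop:stab}, and the original equations by Lemma~\ref{lem:gauge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:main2} to the data of Proposition~\ref{prop:data}. This is possible for small $\hbar$, because $\hbar^2\ll\hbar^{3/2}$. It gives the first bound in \eqref{eq:main}, and the second follows from \eqref{eq:prod}.

Also $\nrm{\phi-\cU\tilde\phi}_{L^2}\lesssim\hbar$, and the left-hand side of \eqref{eq:wigner} is invariant under $\cU$. Up to $O(\hbar)$, we may thus replace $\phi$ by $\tilde\phi$. By \eqref{eq:calc} and \eqref{eq:poisson}, we obtain
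\[
\sum_l\iint b\,\tr(a_0^\dagger a_0)\,dp\,d\mathrm{vol}_{\go_t}+O(\hbar).
\]
Now \eqref{eq:wigner} follows from Proposition~\ref{prop:aux}(2) and $J=E\,(\det\go_t)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Write the spacetime as $\R\times S$ with $\go=-\nu^2dt^2+\go_t$ \cite{BS}. Choose a compact set $\mathcal K\subset(0,t_*)\times S$ such that the given compact set lies in the interior of $\mathcal O=I^-(\mathcal K)\cap\{t\ge0\}$. By global hyperbolicity, $\overline{\mathcal O}$ is compact.

Take a compact connected smooth domain $S'\subset S$ whose interior contains the projection of $\overline{\mathcal O}$ and a point where $f(0,x,\cdot)\not\equiv0$. Let $\Sigma$ be its double, and extend $\nu$ and $\go_t$ to $\Sigma$. Cut off $\sqrt{f(0)}$ inside $S'$, without changing it near this point or on $\overline{\mathcal O}$, and solve the Vlasov equation on $[0,t_*]\times\Sigma$. The new pair $(\go,f)$ agrees with the old one on $\mathcal O$. Hence the smooth tensor
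\[
\mathcal R=\Ric(\go)-\tfrac12R(\go)\,\go+\Lambda\go-T^f
\]
vanishes on $\mathcal O$.

Replace $T$ by $T+\mathcal R$ in \eqref{eq:R1} and \eqref{eq:constr}. Propositions~\ref{prop:stab} and~\ref{prop:data} use the Einstein equation for $(\go,f)$ only through the fact that $(\go,T^f)$ solves \eqref{eq:R1} and \eqref{eq:constr}. They therefore apply to the modified equations, and give a solution satisfying \eqref{eq:main}.

Since $g\to\go$ uniformly, for small $\hbar$ the causal past for $g$ of a fixed neighbourhood of the given compact set lies in $\mathcal O$. There the equations are unmodified, and the proof of Lemma~\ref{lem:gauge} applies by finite speed of propagation.
\end{proof}

\subsection{Construction of the auxiliary field}\label{sec:aux}

It remains to solve a linear problem on $\go$. This is a standard transport construction. The point that needs care is the absence of a term of order $\hbar$ in the stress-energy tensor, since Theorem~\ref{thm:main2} only tolerates errors smaller than $\hbar^{3/2}$.

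\begin{proof}[Proof of Proposition~\ref{prop:aux}]
Fix a chart, and write $g$ for $\go$ and $f$ for $f_l$. Let $\mathcal A=\R$ in the scalar case. In the Dirac case, let $\mathcal A$ be the real algebra generated by the $\gamma^a$. In both cases $\mathcal A$ is stable under $\dagger$, and the trace is real on $\mathcal A$. Moreover, the spin connection takes values in $\mathcal A$.

\emph{Transport equations.} Put $\varpi=\sum_j\partial_{x_j}\partial_{p_j}\omega$. By \eqref{eq:calc}, the symbol of $\Omega$ has an expansion in $\eta$ with real coefficients, which begins with $\omega+\frac\eta2\varpi$ near $\supp f$. Let $c$ be a symbol supported in $\supp f$. Applying $D_\mu$ to $\Op(c)\tilde U$ replaces $c$ by
\[
p_\mu c+\eta Y_\mu c+\cdots,\qquad Y_j=\partial_{x_j},\qquad Y_0=\partial_t-\nabla_x\omega\cdot\nabla_p-\tfrac12\varpi .
\]
All terms of this expansion in $\eta$ are differential operators with real coefficients.

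Let $P=m^2-\hbar^2\Box_g$, respectively $P=m^2-\slashed D^2$. Since $p^\mu p_\mu=-m^2$, applying $P$ replaces $c$ by
\[
\eta\mathcal P_1c+\eta^2\mathcal P_2c+O(\hbar^3),
\]
where $\mathcal P_1$ and $\mathcal P_2$ are differential operators with coefficients in $\mathcal A$.

We compute $\mathcal P_1$ in the scalar case. Let $\hat Y_\mu$ be the vector field part of $Y_\mu$, and let
\[
\cX=\partial_t+\nabla_p\omega\cdot\nabla_x-\nabla_x\omega\cdot\nabla_p
\]
be the generator of the geodesic flow, so that $\cX f=0$. We have
\[
\partial_{p_j}\omega=p^j/p^0,\qquad -g^{\mu\nu}\Gamma^\lambda_{\mu\nu}=|g|^{-1/2}\partial_\mu(|g|^{1/2}g^{\mu\lambda}),
\]
with $|g|=|\det g|$. It follows that
\[
\mathcal P_1=2p^\mu Y_\mu+g^{\mu\nu}\hat Y_\mu p_\nu-g^{\mu\nu}\Gamma^\lambda_{\mu\nu}p_\lambda
=2p^0\cX-p^0\varpi+|g|^{-1/2}\hat Y_\mu\big(|g|^{1/2}p^\mu\big).
\]
Furthermore,
\[
\hat Y_\mu\big(|g|^{1/2}p^\mu\big)=\hat Y_0J+\partial_{x_j}(J\partial_{p_j}\omega)=\cX J+J\varpi .
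\]
Hence
\[
\mathcal P_1c=2p^0J^{-1/2}\,\cX\big(J^{1/2}c\big).
\]
In the Dirac case, the Lichnerowicz formula gives the same expression, with $\cX$ replaced by the spinor covariant derivative along geodesics.

Set $c_0=(f/J)^{1/2}\tau$. In the scalar case $\tau=1$. In the Dirac case, $\tau\in\mathcal A$ is parallel along geodesics, and is initially a positive multiple of the identity, to be chosen below. Then $\mathcal P_1c_0=0$. Let $c_1$ solve
\[
\mathcal P_1c_1=-\mathcal P_2c_0,\qquad c_1|_{t=0}=0 .
\]
It is smooth, takes values in $\mathcal A$, and is supported in the invariant set $\supp f$. For $c=c_0+\eta c_1$ we obtain
\[
P\Op(c)\tilde U\in\hbar^3\Op(\cS)\tilde U .
\]
In the scalar case we take $a=c$. In the Dirac case we take for $a$ the symbol of $(m-\slashed D)\Op(c)\tilde U$, truncated after the term in $\eta^2$. Since $(m+\slashed D)(m-\slashed D)=P$, this proves (1). In both cases $a_0$, $a_1$ and $a_2$ take values in $\mathcal A$.

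\emph{Principal symbol.} Assertion (2) is clear in the scalar case. In the Dirac case, $a_0=(f/J)^{1/2}u$ with $u=(m-\slashed p)\tau\ne0$. From $\slashed p^2=m^2$ we get $(\slashed p+m)u=0$. The identity $\gamma^b\slashed p+\slashed p\gamma^b=-2p^b$ then gives
\[
\tr(u^\dagger\gamma^0\gamma^bu)=\frac{p^b}m\,\tr(u^\dagger\gamma^0u).
\]
Taking $b=0$ shows that $\tr(u^\dagger\gamma^0u)>0$. This quantity is constant along geodesics, because $u$ is parallel. We choose the initial value of $\tau$ so that it equals $m$, which proves (2).

\emph{Stress-energy tensor.} By \eqref{eq:poisson}, each component of the stress-energy tensor of $\Op(a)\tilde U$ is, up to $O(\hbar^\infty)$, a sum of terms
\[
\re\int\tr\big(b^\dagger b'\big)\,dp,
\]
where $b$ and $b'$ have expansions in $\eta$ with coefficients in $\mathcal A$. The term of order zero is $\int p_\mu p_\nu f\,dp/J$, by (2) and $p^\mu p_\mu=-m^2$. The term of order one is the real part of $\eta=-i\hbar$ times a real number, and so it vanishes. The remainder is $O(\hbar^2)$ with all its derivatives. The charts occupy orthogonal subspaces of $\cH$, so their contributions add up, which proves (3).
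\end{proof}

\end{document}
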